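\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Lattices with long shadows]{Finiteness of lattices with long shadows via inner automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a positive-definite unimodular lattice of rank $n$ with no vector of norm $1$ and no characteristic vector of norm less than $n-8k$ satisfies $n\le 64k^2+8k$.
This answers a question of Elkies for all $k$.
We also obtain a linear bound for lattices whose shells are spherical $2$-designs, and a quadratic bound for integral lattices of arbitrary determinant.
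As a consequence, the smooth definite $4$-manifolds bounded by a given rational homology sphere have only finitely many intersection forms, up to summands $\langle\pm1\rangle$.
\end{abstract}
\maketitle

\section{Introduction}

The shortest characteristic vectors of a lattice play a role both in the theory of modular forms and in the topology of $4$-manifolds.
Let $L$ be a positive-definite integral lattice of rank $n$.
An element $w$ of the dual lattice $L^*$ is \emph{characteristic} if $(w|v)\equiv(v|v)\pmod 2$ for all $v\in L$.
The \emph{defect} of $L$ is
$$\delta(L)=n-\min\{(w|w)\mid w\in L^*\text{ is characteristic}\}.$$
It is unchanged by adding orthogonal summands $\Z$, so one may assume that $L$ has no vector of norm $1$.
If $L$ is unimodular, then $\delta(L)$ is divisible by $8$.

In 1995, Elkies \cite{El1} showed that $\delta(L)>0$ for every unimodular lattice $L$ other than $\Z^n$.
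In \cite{El2} he classified the unimodular lattices of defect $8$ and asked the following question.
Let $N_k$ be the supremum of the ranks of the unimodular lattices with no vector of norm $1$ and with defect at most $8k$.
Is $N_k$ finite for every $k$?
His classification gives $N_1=23$, and direct sums of the shorter Leech lattice give $N_k\ge23k$.
Gaulter \cite{Ga1} proved that $N_2$ and $N_3$ are finite, and later that $N_2\le89$ \cite{Ga2}.
Nebe and Venkov \cite{NV} obtained the sharp bound $46$ for $k=2$ among lattices of minimum at least $3$.
We know of no earlier proof that $N_k$ is finite for any $k\ge4$.

By the work of Fr{\o}yshov \cite{Fr1} and of Ozsv\'ath and Szab\'o \cite{OS}, the defect of the intersection form of a smooth definite $4$-manifold is bounded in terms of its boundary $Y$, provided that $Y$ is a rational homology sphere.
With this application in view, Owens and Strle \cite{OwS} extended the theorem of \cite{El1} to lattices of arbitrary determinant.
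Choe and Park \cite{CP} proved that $Y$ bounds only finitely many negative-definite forms, up to summands $\langle-1\rangle$, under the hypothesis that $Y$ also bounds a smooth positive-definite manifold.

We answer the question of Elkies, extend the answer to all integral lattices, and remove this hypothesis.
Our results are as follows (see Theorems \ref{Thm:uni}, \ref{Thm:lin}, \ref{Thm:int} and \ref{Thm:top}).

\begin{theorem}\label{Thm:main}
Let $L$ be a positive-definite integral lattice of rank $n$ and defect $\delta$ which has no vector of norm $1$.
\begin{enumerate}[{\rm (1)}]
\item If $L$ is unimodular, then $n\le\delta^2+\delta$. Hence $N_k\le 64k^2+8k$ for all $k$.
\item If $L$ is unimodular and all of its shells are spherical $2$-designs, then $n\le 85\,\delta$.
\item Whatever the determinant of $L$, we have $n\le\delta^2+9\delta+15$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thm:main2}
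Let $Y$ be a rational homology $3$-sphere.
Up to isometry and summands $\langle\pm1\rangle$, only finitely many definite lattices are intersection forms of smooth compact $4$-manifolds with boundary $Y$.
\end{theorem}

Table \ref{T:Nk} compares Theorem \ref{Thm:main} (1) with the bounds quoted above.
We do not determine whether $N_k$ grows linearly.
Part (2) gives linear growth within a class that contains all direct sums of the shorter Leech lattice.

\begin{table}[bht]
\caption{Upper bounds for $N_k$}\label{T:Nk}
\begin{tabular}{|c|c|c|c|c|}
\hline
$k$&$1$&$2$&$3$&$\ge4$\\\hline\hline
\cite{El2,Ga1,Ga2}&$23$&$89$&$8388630$&none\\\hline
Theorem \ref{Thm:main} (1)&$72$&$272$&$600$&$64k^2+8k$\\\hline
\end{tabular}
\end{table}

Our starting point is the method of Lam and Shimakura \cite{LS}.
They twist a holomorphic vertex operator algebra by an inner involution, for which Li's $\Delta$-operator \cite{Li} makes the weights of the twisted module explicit.
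They then use modularity on $\Gamma_0(2)$ to convert the lowest weight of that module into information about the untwisted sector \cite[\S\S3--4]{LS}.
The defect of a unimodular lattice $L$ is such a lowest weight in disguise.
Indeed, the parity involution of the lattice superalgebra $V_L$ is inner, and its twisted module has lowest weight $(n-\delta)/8$.

First, we apply this method to the trace of a second inner involution, indexed by a class $c\in L/2L$, on that twisted module.
The trace turns out to vanish unless $c$ contains a vector of norm at most $\delta/2$.
It follows that the shortest characteristic vectors define a Boolean function on $L/2L$ whose Fourier transform is supported on short classes.
It also follows that the vectors defining the facets of the Voronoi cell of $L$ have norm at most $\delta/2+1$.

Next, we use the principle that a Boolean function of low degree has small total influence (cf.\ \cite{NS}).
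In place of coordinate directions we use the facet vectors, which form a tight frame when suitably weighted.
If $n$ is large compared with $\delta^2$, then a typical shortest characteristic vector $w$ and a typical facet vector $v$ satisfy $(w|v)=\pm(v|v)$.
When $L$ has no vector of norm $1$, this makes $w$ too long.

Finally, Theorem \ref{Thm:main} (2) is obtained by replacing the facet vectors with a Gaussian measure on $L$, and (3) is deduced from (1) by an averaging argument.

Section 2 contains two lemmas from the geometry of numbers.
Section 3 introduces the trace functions, and Section 4 proves an inequality for their lowest weights.
Sections 5, 6 and 7 treat the three parts of Theorem \ref{Thm:main} in turn.
Section 8 gives the application to $4$-manifolds.

\begin{center}
{\bf Notations}

\begin{small}
\begin{tabular}{ll}\\
$(\cdot|\cdot)$, $|x|^2$& the inner product and the norm on $E=\R\otimes_\Z L$.\\
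$w$& a characteristic vector of the unimodular lattice $L$.\\
$\mu(a)$& the least norm of a vector in the coset $a+L$, for $a\in E$.\\
$M(a)$& the set of vectors of norm $\mu(a)$ in $a+L$.\\
$\nu(c)$& the least norm of a vector in $c+2L$, for $c\in L$.\\
$W$& the set $M(w/2)$ of shortest vectors of the shadow $w/2+L$.\\
$R$& the set of Voronoi relevant vectors of $L$.\\
$\Gamma_X$, $p_X$& the autocorrelation of $X\subset W$ modulo $2L$, and its spectral measure.
\end{tabular}
\end{small}
\end{center}

\section{Preliminary}

In this section, we fix notation and prove two classical facts about shortest vectors in cosets.

All lattices are positive-definite unless stated otherwise.
An integral lattice is uniquely an orthogonal sum $\Z^s\oplus L_0$ in which $L_0$ has no vector of norm $1$, and its defect equals $\delta(L_0)$.

Up to the end of \S\ref{Sec:cov}, $L$ is a unimodular lattice of rank $n\ge1$ and defect $\delta$, and $w$ is a characteristic vector of $L$.
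With the notation listed above, $\nu(c)=4\mu(c/2)$.
The characteristic vectors form the coset $w+2L$, so
\begin{equation}\label{Eq:W}
4|x|^2=\nu(w)=n-\delta\qquad\text{for all }x\in W.
\end{equation}

\begin{lemma}\label{Lem:diff}
Let $a\in E$ and $x,x'\in M(a)$.
Then $|x-x'|^2=\nu(x-x')$.
In particular, distinct elements of $M(a)$ are incongruent modulo $2L$.
\end{lemma}
\begin{proof}
For $y\in L$ we have $|x-y|^2+|x'+y|^2\ge|x|^2+|x'|^2$.
Both pairs of vectors have sum $x+x'$.
Hence the parallelogram law gives $|x-x'-2y|^2\ge|x-x'|^2$.
\end{proof}

A non-zero vector $v\in L$ is \emph{relevant} if $\pm v$ are the only vectors of least norm in $v+2L$.
Let $\mathcal V=\{x\in E\mid |x|\le|x-y|\text{ for all }y\in L\}$ be the Voronoi cell, which has volume $1$.
By Voronoi's theorem (see \cite[Chapter 21]{CS}), the facets of $\mathcal V$ are the sets $F_v=\mathcal V\cap(v+\mathcal V)$, where $v$ runs over the set $R$ of relevant vectors.

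\begin{lemma}\label{Lem:frame}
There are positive numbers $\alpha_v$, $v\in R$, such that
$$\sum_{v\in R}\alpha_v(x|v)^2=|x|^2\quad\text{for all }x\in E,\qquad\text{and hence}\qquad\sum_{v\in R}\alpha_v|v|^2=n.$$
\end{lemma}
\begin{proof}
The facet $F_v$ has outer unit normal $v/|v|$.
It is preserved by $y\mapsto v-y$, so its centroid is $v/2$.
The vector field $y\mapsto(x|y)x$ has divergence $|x|^2$.
The divergence theorem on $\mathcal V$ therefore gives the first identity with $\alpha_v=\mathrm{vol}_{n-1}(F_v)/(2|v|)$.
Summing it over an orthonormal basis gives the second.
\end{proof}

\section{Inner automorphisms, twisted modules and trace functions}

In this section, we define the trace functions and compute their modular transformations.

\subsection{Twisted modules of lattice superalgebras}
Let $V_L$ be the vertex operator superalgebra associated with $L$.
Each $a\in E$ is an element of weight one, and it defines the inner automorphism $\sigma_a=\exp(-2\pi i\,a_{(0)})$.
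The $\Delta$-operator turns $V_L$ into a $\sigma_a$-twisted module $V_L^{(a)}$ with weight operator
$$L(0)+a_{(0)}+\frac{|a|^2}{2}$$
(cf.\ \cite{Li} and \cite[\S3.1]{LS}).
The charges of this module run over $a+L$, and its lowest weight is $\mu(a)/2$.
The parity involution is $\sigma_{w/2}$.

For $a,b\in E$ and a homogeneous harmonic polynomial $P$ of degree $d$ on $E$, we define the following functions on the upper half-plane:
\begin{align*}
\theta_P[a,b](\tau)&=\sum_{x\in a+L}P(x)\,e^{2\pi i(x|b)}\,e^{\pi i\tau|x|^2},\\
Z_P[a,b](\tau)&=\theta_P[a,b](\tau)\,\eta(\tau)^{-n-2d}.
\end{align*}
Here $\eta$ is the Dedekind eta function.
Up to a phase, $Z_1[a,b]$ is the trace function of $\sigma_{-b}$ on $V_L^{(a)}$.
The proofs below use only these explicit series, so they require no knowledge of vertex algebras.

\subsection{Modular transformations}
Changing $b$ by an element of $L$ multiplies $Z_P[a,b]$ by a constant of absolute value $1$.
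Thus $|Z_P[a,b]|$ depends only on the class of $(a,b)$ in $(E/L)^2$.
Define two permutations of $(E/L)^2$ by
$$S(a,b)=(-b,a),\qquad T(a,b)=(a,\ a+b+w/2).$$

\begin{lemma}\label{Lem:ST}
We have
$$|Z_P[a,b](\tau+1)|=|Z_P[T(a,b)](\tau)|,\qquad |Z_P[a,b](-1/\tau)|=|Z_P[S(a,b)](\tau)|.$$
\end{lemma}
\begin{proof}
For $x=a+y$ with $y\in L$, we have $|x|^2\equiv(y|2a+w)+|a|^2\pmod{2\Z}$.
Hence, on $a+L$, the function $e^{\pi i|x|^2}$ is a constant multiple of $e^{2\pi i(x|a+w/2)}$.
This gives the first identity.

Since $P$ is harmonic, the Fourier transform of $P(x)e^{-\pi i|x|^2/\tau}$ is $\tau^{n/2+d}P(\xi)e^{\pi i\tau|\xi|^2}$, up to a constant of absolute value $1$.
As $L=L^*$, Poisson summation gives
$$|\theta_P[a,b](-1/\tau)|=|\tau|^{n/2+d}\,|\theta_P[-b,a](\tau)|.$$
The second identity now follows from $|\eta(-1/\tau)|=|\tau|^{1/2}|\eta(\tau)|$.
\end{proof}

\section{An inequality for the lowest weights of twisted modules}

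In this section, we compare the orders of a trace function at its cusps.
The resulting inequality takes the place of the dimension formula of \cite[\S4]{LS}.
Its simplest case is the inequality $\delta\ge0$ of \cite{El1}.

\subsection{The inequality}

\begin{theorem}\label{Thm:weight}
Let $P$ be a homogeneous harmonic polynomial of degree $d$.
Let $O\subset(E/L)^2$ be a non-empty finite set stable under $S$ and $T$.
Assume that no $\theta_P[a,b]$ with $(a,b)\in O$ vanishes identically.
Then
$$\frac1{|O|}\sum_{(a,b)\in O}\mu(a)\le\frac{n+2d}{12}.$$
\end{theorem}
\begin{proof}
Choose representatives in $E^2$ and set $F=\prod_{(a,b)\in O}Z_P[a,b]$.
This is a non-zero holomorphic function, and $|F|$ is invariant under $SL(2,\Z)$ by Lemma \ref{Lem:ST}.
For $y=\mathrm{Im}\,\tau\ge1/2$ we have
$$|F(\tau)|\le Ce^{-\pi Ay},\qquad\text{where}\quad A=\sum_{(a,b)\in O}\Big(\mu(a)-\frac{n+2d}{12}\Big).$$
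If $A>0$, then $|F|$ tends to $0$ at the cusp, and so it attains its maximum in the upper half-plane.
Then $F$ is constant and hence zero, a contradiction.
\end{proof}

\subsection{Pairs of inner involutions}

\begin{proposition}\label{Prop:vanish}
Let $c\in L$, and let $f$ be a polynomial on $E$ of degree less than $\nu(c)-\delta/2$.
Then
\begin{enumerate}[{\rm (1)}]
\item $\sum_{x\in W}f(x)\,e^{\pi i(x|c)}=0$;
\item $\sum_{x\in M(c/2)}f(x)\,e^{\pi i(x|w)}=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the subset
$$O=\{(w/2,c/2),\ (c/2,w/2),\ (c/2,c/2)\}$$
of $(E/L)^2$.
The map $S$ exchanges the first two pairs and fixes the third.
The map $T$ fixes the first pair and exchanges the other two.
Hence $O$ is a single orbit.
It has one element if $c\equiv w\pmod{2L}$.
Otherwise it has three, which correspond to the cosets of $\Gamma_0(2)$.
In both cases, by \eqref{Eq:W}, the mean of $\mu(a)$ over $O$ is $(n-\delta+2\nu(c))/12$.

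Let $P$ be homogeneous and harmonic of degree $d<\nu(c)-\delta/2$.
Then this mean exceeds $(n+2d)/12$.
By Theorem \ref{Thm:weight}, $\theta_P[a,b]$ vanishes identically for one pair in $O$, and by Lemma \ref{Lem:ST} it does so for all of them.
The coefficients of lowest order of $\theta_P[w/2,c/2]$ and $\theta_P[c/2,w/2]$ are the sums in (1) and (2) for $f=P$.

The sets $W$ and $M(c/2)$ lie on spheres centred at $0$.
On such a sphere, $f$ agrees with a sum of homogeneous harmonic polynomials of degree at most $\deg f$.
The general case follows.
\end{proof}

Signed sums like those in (2) also occur in Fr{\o}yshov's instanton inequality \cite{Fr2}.

\begin{proposition}\label{Prop:rel}
Every relevant vector $v$ satisfies $|v|^2\le\delta/2+1$.
\end{proposition}
\begin{proof}
We have $M(v/2)=\{\pm v/2\}$.
The polynomial $f(x)=(x|v)+|v|^2/2$ vanishes at exactly one of these two points, so the sum in Proposition \ref{Prop:vanish} (2) is non-zero for $c=v$.
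Hence $1\ge\nu(v)-\delta/2=|v|^2-\delta/2$.
\end{proof}

\section{Unimodular lattices with long shadows}

In this section, we prove Theorem \ref{Thm:main} (1).

\subsection{Fourier analysis on $L/2L$}
Since $L$ is unimodular, the characters of $L/2L$ are the maps $v\mapsto(-1)^{(c|v)}$ with $c\in L/2L$.
In sums over $c\in L/2L$, we always represent $c$ by a vector of norm $\nu(c)$.
For a non-empty subset $X$ of $W$ and $v,c\in L$, set
$$\Gamma_X(v)=\frac{|\{x\in X\mid x-v\in X+2L\}|}{|X|},\qquad
p_X(c)=\frac1{2^n|X|}\Big|\sum_{x\in X}e^{\pi i(x|c)}\Big|^2.$$
The elements of $X$ are distinct modulo $2L$ by Lemma \ref{Lem:diff}.
Hence orthogonality of characters gives
\begin{equation}\label{Eq:Fourier}
\Gamma_X(v)=\sum_{c\in L/2L}p_X(c)(-1)^{(c|v)},\qquad\sum_{c\in L/2L}p_X(c)=1.
\end{equation}

\begin{lemma}\label{Lem:infl}
We have $\sum_{v\in R}\alpha_v\,(1-\Gamma_W(v))\le\delta$.
\end{lemma}
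\begin{proof}
For an integer $j$ we have $1-(-1)^j\le2j^2$.
By \eqref{Eq:Fourier} and Lemma \ref{Lem:frame}, the sum is therefore at most
$$2\sum_{c\in L/2L}p_W(c)\sum_{v\in R}\alpha_v(c|v)^2=2\sum_{c\in L/2L}p_W(c)\,\nu(c).$$
By Proposition \ref{Prop:vanish} (1) with $f=1$, we have $p_W(c)=0$ unless $\nu(c)\le\delta/2$.
\end{proof}

\begin{lemma}\label{Lem:align}
We have $\sum_{v\in R}\alpha_v\,\Gamma_W(v)\,|v|^4\le n-\delta$.
\end{lemma}
\begin{proof}
Let $v\in R$, and let $x,x'\in W$ satisfy $x-v\equiv x'\pmod{2L}$.
By Lemma \ref{Lem:diff}, the vector $x-x'$ has least norm in $v+2L$, so $x-x'=\pm v$.
Since $|x|^2=|x'|^2$, we obtain $2(x|v)=\pm|v|^2$.
Therefore
$$\Gamma_W(v)\,|v|^4\le\frac1{|W|}\sum_{x\in W}4(x|v)^2.$$
Multiply by $\alpha_v$, sum over $R$, and apply Lemma \ref{Lem:frame} and \eqref{Eq:W}.
\end{proof}

\subsection{The bound on the rank}

\begin{theorem}\label{Thm:uni}
Let $L$ be a unimodular lattice of rank $n$, defect $\delta$ and minimum norm $m\ge2$.
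Then
$$n\le\delta+\frac{m}{2(m-1)}\,\delta^2\le\delta+\delta^2.$$
\end{theorem}
\begin{proof}
By Lemma \ref{Lem:frame},
$$n=\sum_{v\in R}\alpha_v\,\Gamma_W(v)\,|v|^2+\sum_{v\in R}\alpha_v\,(1-\Gamma_W(v))\,|v|^2.$$
The first sum is at most $(n-\delta)/m$ by Lemma \ref{Lem:align}.
The second is at most $(\delta/2+1)\delta$ by Proposition \ref{Prop:rel} and Lemma \ref{Lem:infl}.
Hence $(n-\delta)(1-1/m)\le\delta^2/2$.
\end{proof}

\section{Unimodular lattices whose shells are $2$-designs}

In this section, we prove Theorem \ref{Thm:main} (2).
The shells of $L$ are the non-empty sets $L_j=\{v\in L\mid|v|^2=j\}$, $j\ge1$.
They are spherical $2$-designs if
\begin{equation}\label{Eq:design}
\sum_{v\in L_j}(x|v)^2=\frac{j\,|L_j|}{n}\,|x|^2\qquad\text{for all $j$ and all }x\in E.
\end{equation}
This holds, for instance, if the isometry group of $L$ acts irreducibly on $E$.
We set $\lambda=2^{-3/4}$.

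\subsection{A subset of $W$ with small overlaps}
By the minimality of $x\in W$, we have $|2(x|y)|\le|y|^2$ for all $y\in L$.
For $u\in L$, set
$$W(u)=\{x\in W\mid 2(x|u)=|u|^2\}=\{x\in W\mid x-u\in W\}.$$

\begin{lemma}\label{Lem:face}
We have $|W(u)|\le2^{\delta/2-|u|^2}|W|$.
\end{lemma}
\begin{proof}
We may assume that $W(u)\neq\emptyset$ and that the integer $D=|u|^2-\delta/2$ is positive.
By Lemma \ref{Lem:diff}, $|u|^2=\nu(u)$.
Hence
$$C=u/2-M(u/2)=\{y\in L\mid (y|u-y)=0\}.$$

First we show that $|W(u)|\,|C|\le|W|$.
For $x\in W(u)$ and $y\in C$, we have
$$2(x|y)+2(x|u-y)=|u|^2=|y|^2+|u-y|^2.$$
This forces $2(x|y)=|y|^2$, so $x-y\in W$.
It also shows that differences of elements of $W(u)$ are orthogonal to $C$.
Thus $(x,y)\mapsto x-y$ is an injection from $W(u)\times C$ to $W$.

Next we show that $|C|\ge2^D$.
By Proposition \ref{Prop:vanish} (2), we have $\sum_{y\in C}(-1)^{(y|w)}f(y)=0$ whenever $\deg f<D$.
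Apply this to monomials in the coordinates with respect to a basis of $L$, and reduce modulo $2$.
By Lemma \ref{Lem:diff}, $C$ becomes a non-empty subset of $\F_2^n$ over which every polynomial of degree less than $D$ sums to zero.
Such a set has even size, so some coordinate splits it into two non-empty parts.
Each part has the same property with $D-1$ in place of $D$.
By induction, $|C|\ge2^D$.
\end{proof}

The choice made in the next proof is the usual way to produce a spread family (cf.\ \cite{ALWZ}).

\begin{lemma}\label{Lem:spread}
There is a non-empty subset $X$ of $W$ such that
\begin{enumerate}[{\rm (1)}]
\item $|\{x\in X\mid x-v\in X\}|\le\lambda^{|v|^2}|X|$ for all $v\in L$;
\item $p_X(c)=0$ unless $\nu(c)\le5\delta/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $u\in L$ maximizing $|W(u)|\,\lambda^{-|u|^2}$, and set $X=W(u)$.
The maximum is at least $|W|$, the value at $0$.
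Hence $|u|^2\le2\delta$ by Lemma \ref{Lem:face}.

If $x$ and $x-v$ both lie in $X$, then $(u|v)=0$ and $x\in W(u+v)$.
Thus (1) follows from the maximality of $u$.

On $W$, the function $|u|^2/2-(x|u)$ takes values in $\{0,1,\dots,|u|^2\}$, and $X$ is its zero set.
So the indicator function of $X$ agrees on $W$ with a polynomial of degree $|u|^2$.
Now (2) follows from Proposition \ref{Prop:vanish} (1).
\end{proof}

\subsection{Gaussian averages}
For $0<q<1$ and $t\in E$, set
$$\vartheta(q,t)=\sum_{v\in L}q^{|v|^2}e^{2\pi i(v|t)},\qquad\vartheta(q)=\vartheta(q,0),\qquad\psi(s)=\log\vartheta(e^s)\quad(s<0).$$
By Poisson summation, $\vartheta(q,t)>0$.
The following lemma is a special case of an inequality of Regev and Stephens-Davidowitz \cite{RS}.
We include their argument.

\begin{lemma}\label{Lem:RS}
Assume \eqref{Eq:design}, and let $q=e^s$.
Then
$$\vartheta(q,t)\ge\vartheta(q)\exp\big(-2\pi^2|t|^2\psi'(s)/n\big).$$
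\end{lemma}
\begin{proof}
For $c\in L/2L$, let $A_c(t)=\sum_{v\in c+2L}q^{|v|^2/2}e^{2\pi i(v|t)}$, which is real.
The substitution $(y,y')\mapsto(y+y',y-y')$ gives
$$\vartheta(q,t+t')\,\vartheta(q,t-t')=\sum_{c\in L/2L}A_c(t)A_c(t').$$
By the Cauchy--Schwarz inequality, $\vartheta(q,t)^4\le\vartheta(q,2t)\,\vartheta(q)^3$.
Hence $\phi(t)=\vartheta(q,t)/\vartheta(q)$ satisfies $\phi(t)\ge\phi(2^{-j}t)^{4^j}$ for all $j\ge0$.
By \eqref{Eq:design}, we have $\phi(t)=1-2\pi^2|t|^2\psi'(s)/n+O(|t|^4)$.
Letting $j\to\infty$ proves the lemma.
\end{proof}

\begin{proposition}\label{Prop:diffineq}
Assume \eqref{Eq:design}.
For $s\le\log\lambda$, we have
$$\psi(s)-2\psi(s+\log\lambda)\le\frac{5\pi^2\delta}{4n}\,\psi'(s).$$
\end{proposition}
\begin{proof}
Let $q=e^s$, let $X$ be as in Lemma \ref{Lem:spread}, and set $G=\sum_{v\in L}q^{|v|^2}\Gamma_X(v)$.
By \eqref{Eq:Fourier} and Lemmas \ref{Lem:spread} (2) and \ref{Lem:RS},
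$$G=\sum_{c\in L/2L}p_X(c)\,\vartheta(q,c/2)\ge\vartheta(q)\exp\Big(-\frac{5\pi^2\delta}{4n}\psi'(s)\Big).$$

On the other hand, Lemmas \ref{Lem:diff} and \ref{Lem:spread} (1) give $\Gamma_X(v)\le\sum_{v'}\lambda^{|v'|^2}$, where $v'$ runs over the vectors of least norm in $v+2L$.
Write $v=y+y'$ and $v'=y-y'$ with $y,y'\in L$.
Then $(y|y')\ge0$, because $|v'|\le|v|$.
Since $q\le\lambda$,
$$q^{|v|^2}\lambda^{|v'|^2}=(\lambda q)^{|y|^2+|y'|^2}(q/\lambda)^{2(y|y')}\le(\lambda q)^{|y|^2+|y'|^2}.$$
Therefore $G\le\vartheta(\lambda q)^2$.
The proposition follows by taking logarithms.
\end{proof}

\begin{theorem}\label{Thm:lin}
Let $L$ be a unimodular lattice of rank $n$ and defect $\delta$ with no vector of norm $1$.
If \eqref{Eq:design} holds, then $n\le85\,\delta$.
\end{theorem}
\begin{proof}
Set $r(s)=\psi'(s)/\psi(s)$.
As $s\to-\infty$, this tends to the minimum norm of $L$, which is at least $2$.
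Poisson summation gives
$$\psi(s)=\frac n2\log\frac{\pi}{-s}+\psi(\pi^2/s).$$
The last term is positive and decreasing in $s$.
Hence $\psi(-1)\ge(n/2)\log\pi$ and $\psi'(-1)\le n/2$, so that $r(-1)<1$.

Let $1<\rho<2$, and let $s$ be the least number with $r(s)=\rho$.
Then $s<-1<\log\lambda$.
Moreover $r\ge\rho$ on $(-\infty,s]$, which gives $\psi(s+\log\lambda)\le\lambda^\rho\psi(s)$.
By Proposition \ref{Prop:diffineq},
$$1-2\lambda^\rho\le\frac{5\pi^2\delta\rho}{4n}.$$
Letting $\rho\to2$, we obtain $n\le5\pi^2\delta/(2-\sqrt2)\le85\,\delta$.
\end{proof}

\section{Integral lattices of arbitrary determinant}

In this section, we prove Theorem \ref{Thm:main} (3).

\subsection{The covering radius of a unimodular lattice}\label{Sec:cov}
The next lemma combines two inequalities.
The first is closely related to the height formula of \cite{dJS}, and we derive it from Theorem \ref{Thm:weight}.
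The second is due to Magazinov \cite{Ma}.

\begin{lemma}\label{Lem:cov}
If $L$ is unimodular of rank $n$, then $\mu(t)\le n/4$ for all $t\in E$.
\end{lemma}
\begin{proof}
Let $\bar\mu$ be the mean of the continuous function $\mu$ on the torus $E/L$.
For even $N$, let $O_N$ be the set of $N$-torsion points $(a,b)$ of $(E/L)^2$ for which $\theta_1[a,b]$ does not vanish identically.
It is stable under $S$ and $T$ by Lemma \ref{Lem:ST}.
The function $(a,b)\mapsto\theta_1[a,b](i)$ is real-analytic and non-zero at $(0,0)$.
Its zeros thus form a closed null set in $(E/L)^2$.
Hence the proportion of $N$-torsion points that lie in $O_N$ tends to $1$ as $N\to\infty$.
Theorem \ref{Thm:weight} then gives $\bar\mu\le n/12$.

By the parallelogram law, $\mu(t)+\mu(2a+t)\le2\mu(a+t)+2\mu(a)$.
Averaging over $a\in E/L$ gives $\mu(t)\le3\bar\mu$.
\end{proof}

\subsection{Reduction to the unimodular case}

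\begin{theorem}\label{Thm:int}
Let $\Lambda$ be an integral lattice of rank $n$ and defect $\delta$ with no vector of norm $1$.
Then $\delta\ge-3$ and $n\le\delta^2+9\delta+15$.
In particular, $n<(\delta+5)^2$.
\end{theorem}
\begin{proof}
Every integral lattice of rank $n$ is contained in a unimodular lattice of rank $n+3$ \cite{CS5}.
Indeed, $\Q\otimes\Lambda$ embeds in $\Q^{n+3}$ by the Hasse--Minkowski theorem.
A maximal integral lattice in $\Q^{n+3}$ is unimodular, because its discriminant form is both anisotropic and Witt trivial.
Let $L\supset\Lambda$ be such a lattice, and let $w$, $E$ and $\mu$ refer to $L$.

Let $H$ be the group of all $y\in E$ with $(y|\Lambda)\subset\Z$.
It is closed and contains $L$.
For $y\in H$, the orthogonal projection to $\R\otimes\Lambda$ of any vector in $w+2y+2L$ is a characteristic element of $\Lambda^*$.
Hence
\begin{equation}\label{Eq:proj}
n-\delta\le4\mu(w/2+y)\qquad\text{for all }y\in H.
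\end{equation}
Taking $y=0$, we get $0\le\delta(L)\le\delta+3$.
Write $L=\Z e_1\oplus\dots\oplus\Z e_s\oplus L_0$, where $|e_j|^2=1$ and $L_0$ has no vector of norm $1$.
By Theorem \ref{Thm:uni}, the rank $r=n+3-s$ of $L_0$ satisfies
\begin{equation}\label{Eq:r}
r\le(\delta+3)(\delta+4).
\end{equation}

Each $(w|e_j)$ is odd, and $4\,\mathrm{dist}(1/2+h,\Z)^2\le(1+\cos2\pi h)/2$ for all $h\in\R$.
Applying Lemma \ref{Lem:cov} to $L_0$, we therefore obtain
$$4\mu(w/2+y)\le r+\sum_{j=1}^s\frac{1+\cos2\pi(y|e_j)}{2}.$$
By duality, $\Lambda=\{x\in E\mid(x|H)\subset\Z\}$.
Since $e_j\notin\Lambda$, the character $y\mapsto e^{2\pi i(y|e_j)}$ of the compact group $H/L$ is non-trivial, so its mean is zero.
Averaging \eqref{Eq:proj} over $H/L$ now gives
$$n-\delta\le r+\frac s2=\frac{n+3+r}{2}.$$
Thus $n\le2\delta+3+r$, and the theorem follows from \eqref{Eq:r}.
\end{proof}

\section{Definite $4$-manifolds with a given boundary}

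In this section, we deduce Theorem \ref{Thm:main2}.
All manifolds are smooth, compact, connected and oriented.

Let $Y$ be a rational homology $3$-sphere.
Ozsv\'ath and Szab\'o associate a rational number $d(Y,\mathfrak t)$ with each of the finitely many $\mathrm{Spin}^c$ structures $\mathfrak t$ on $Y$.
Let $d(Y)$ be the largest of these numbers.

\begin{proposition}[{\cite[Theorem 9.6]{OS}}]\label{Prop:OS}
Let $X$ be a negative-definite $4$-manifold with boundary $Y$.
Then every $\mathrm{Spin}^c$ structure $\mathfrak s$ on $X$ satisfies
$$c_1(\mathfrak s)^2+b_2(X)\le4d(Y,\mathfrak s|_Y).$$
\end{proposition}

\begin{theorem}\label{Thm:top}
Let $X$ be a negative-definite $4$-manifold with boundary $Y$.
Let $\Lambda$ be the group $H_2(X;\Z)/\mathrm{Tors}$, equipped with the negative of the intersection form.
Then $\Lambda\cong\Z^s\oplus\Lambda_0$, where
$$\mathrm{rank}\,\Lambda_0<(4d(Y)+5)^2,\qquad\det\Lambda_0\le|H_1(Y;\Z)|.$$
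In particular, $Y$ determines $\Lambda_0$ up to finitely many possibilities.
\end{theorem}
\begin{proof}
We identify $H^2(X;\Z)/\mathrm{Tors}$ with $\Lambda^*$.
The manifold $X$ admits a $\mathrm{Spin}^c$ structure, and its first Chern class is characteristic.
Twisting the structure by $h\in H^2(X;\Z)$ adds $2h$ to this class.
So every characteristic element $w\in\Lambda^*$ is the image of some $c_1(\mathfrak s)$, and then $c_1(\mathfrak s)^2=-|w|^2$.
By Proposition \ref{Prop:OS}, $\delta(\Lambda)\le4d(Y)$.

Write $\Lambda=\Z^s\oplus\Lambda_0$, where $\Lambda_0$ has no vector of norm $1$.
Then $\delta(\Lambda_0)=\delta(\Lambda)$, and Theorem \ref{Thm:int} gives the bound on the rank.
The homology sequence of the pair $(X,Y)$ shows that $\Lambda^*/\Lambda$ is a subquotient of $H_1(Y;\Z)$, which gives the bound on the determinant.
By Hermite's theorem, there are only finitely many integral lattices of bounded rank and determinant.
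\end{proof}

Applying this theorem to $Y$ and to $Y$ with the opposite orientation, we obtain Theorem \ref{Thm:main2}.

\end{document}
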